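\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ddbar}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\Mb}{\overline{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}

\title{Tian--Yau-type metrics from compact approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Song proved that the complement of a smooth anti-canonical K3 divisor with nef and big normal bundle in a compact K\"ahler threefold carries a complete Ricci-flat K\"ahler metric in every K\"ahler class with positive exceptional periods. We give a short proof that uses no model at infinity. The metric is a limit of K\"ahler metrics of nonnegative Ricci curvature, given by Yau's theorem on the compact threefold. A convex function of one variable controls their potentials, and the Li--Yau Harnack inequality shows that the limit is complete. The analysis works in every dimension $n\geq2$.
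\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

On a compact K\"ahler manifold, Yau's theorem \cite{Yau} prescribes the volume form of a K\"ahler metric in a given class. On the complement of an anti-canonical divisor the Ricci-flat volume form has infinite mass, and a solution must also be shown to be complete. Tian and Yau \cite{TY} solved this problem for a smooth anti-canonical divisor in a Fano manifold. Their method, refined by Hein \cite{Hein}, starts from a complete model metric whose Ricci potential decays fast enough, and perturbs it to an exact solution.

The work in later applications lies mostly in the model. When the normal bundle is ample, Chen \cite{Chen} reached prescribed cohomology classes by correcting the Calabi ansatz iteratively. Song \cite{Song} allowed a nef and big normal bundle for K3 divisors in threefolds. That model is a generalized Gibbons--Hawking ansatz over a family of K3 metrics glued from orbifold and ALE pieces. It is corrected four times, using a uniform inverse of the Laplacian on weighted spaces, before the Tian--Yau--Hein theorem applies. For reducible divisors, see Collins--Li \cite{CL} and Li--Liu \cite{LL}.

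In this paper we prove Song's theorem without constructing a model. To state it, let $\Mb$ be a smooth compact K\"ahler threefold and $D\in|-K_{\Mb}|$ a smooth K3 surface whose normal bundle $L=\mathcal{O}_{\Mb}(D)|_D$ is nef and big. Put $M=\Mb\setminus D$, and let $\Omega_M$ be a meromorphic volume form with divisor $-D$. Let $E_1,\ldots,E_N$ be the irreducible curves in $D$ on which $L$ has degree zero. Since $H^1(D,\mathbb{R})=0$, the Gysin sequence shows that a class $\mathfrak{c}\in H^2(M,\mathbb{R})$ extends to a class $\bar{\mathfrak{c}}\in H^2(\Mb,\mathbb{R})$, unique up to multiples of $[D]$.

\begin{definition}[\cite{Song}]
The exceptional periods of $\mathfrak{c}$ are the numbers $p_i(\mathfrak{c})=\bar{\mathfrak{c}}\cdot E_i$. They do not depend on the extension, because $D\cdot E_i=0$.
\end{definition}

\begin{theorem}[Song]\label{main}
Let $\mathfrak{c}\in H^2(M,\mathbb{R})$ be a K\"ahler class with $p_i(\mathfrak{c})>0$ for all $i$. Then $M$ has a complete Ricci-flat K\"ahler metric $\omega_{\mathrm{CY}}$ with
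\begin{equation}
[\omega_{\mathrm{CY}}]=\mathfrak{c},\qquad \omega_{\mathrm{CY}}^3=6\sqrt{-1}\,\Omega_M\wedge\overline{\Omega}_M.
\end{equation}
\end{theorem}

The exceptional curves are needed only to extend $\mathfrak{c}$ to a K\"ahler class on $\Mb$. After that step, the theorem is a case of the following one.

\begin{theorem}\label{general}
Let $\Mb$ be a connected compact K\"ahler manifold of dimension $n\geq2$, let $D\in|-K_{\Mb}|$ be smooth and connected, and let $\Omega_M$ be a meromorphic volume form with divisor $-D$. Suppose that $\mathcal{O}_{\Mb}(D)$ has a smooth Hermitian metric whose curvature form $\alpha$ satisfies $\alpha\geq0$ and $\alpha^2\not\equiv0$. Then for every K\"ahler form $\kappa$ on $\Mb$ there is a smooth function $\phi$ on $M=\Mb\setminus D$ such that $\omega=\kappa+\ddbar\phi$ is a complete K\"ahler metric and
\begin{equation}\label{mu}
\omega^n=\mu:=n!\,\sqrt{-1}^{\,n^2}\,\Omega_M\wedge\overline{\Omega}_M.
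\end{equation}
\end{theorem}

By the base point free theorem, the curvature hypothesis holds on every weak Fano manifold of dimension at least two. Taking $\kappa=\alpha$ on a Fano manifold recovers the existence statement of Tian and Yau. Our method says less about the geometry at infinity than the construction in \cite{Song}, which gives a metric uniformly equivalent to an explicit model. We do not claim that the two metrics coincide.

The proof runs as follows. Let $\tau=-\log|S|^2$, where $S$ is a defining section of $D$. Yau's theorem gives metrics $\omega_t\in[\kappa+t\alpha]$ on $\Mb$ with volume form $\mu/(1+\epsilon e^\tau)$, where $\epsilon\to0$ as $t\to\infty$. They have nonnegative Ricci curvature. On $M$ we write $\omega_t=\kappa+\ddbar\phi_t$, and the main estimate is
\begin{equation}\label{key}
\tau-C\leq\phi_t\leq C\tau^{3/2}.
\end{equation}
The maximum of $\phi_t$ on small circles around $D$ is essentially a convex function of $\tau$, and $\phi_t$ is close to this maximum outside a set of small measure. The comparison principle bounds the convex function from both sides, which leads to \eqref{key}. The Chern--Lu inequality then gives a smooth limit on $M$. Finally, a solution of the heat equation on $\Mb$ lies between $\tau-\phi_t/t$ and $\phi_t$, up to controlled errors. Its Harnack inequality bounds $\tau$ by the square of the distance, so the limit is complete.

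Several ingredients come from earlier work. The closest construction we know is that of J.~Liu \cite{Liu}, who obtains Calabi--Yau metrics of Euclidean volume growth from Monge--Amp\`ere equations on a fixed compactification. The estimates there come from comparison with an asymptotic cone. Biquard and Guenancia \cite{BG} recover the Tian--Yau metric as a limit of conical metrics on $\Mb$, by a gluing that takes it as an input. Regularizing a volume form by $|S|^2+\epsilon$ while keeping a lower Ricci bound is familiar from \cite{CDS,Tian15}. Combining convexity in logarithmic coordinates with exponential integrability on each annulus is an idea of Y.~Li \cite[Section 4]{Li}, introduced for degenerations of compact Calabi--Yau manifolds. Our pointwise lower bound adapts B\l ocki's use of the Alexandrov--Bakelman--Pucci argument \cite{Blocki}. The extension of the K\"ahler class follows Song's argument, and we include its proof.

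Section~\ref{s2} extends the K\"ahler class and defines the metrics $\omega_t$. Section~\ref{s3} proves \eqref{key}. Section~\ref{s4} passes to the limit and proves completeness.

We write $\Delta_\omega u=\tr_\omega\ddbar u$. A smooth function $u$ is called $\theta$-psh if $\theta+\ddbar u\geq0$. Positive constants $c,C,\gamma$ may change from line to line. They depend only on the fixed data, and never on the parameters $t$ and $T$.

\section{The compact approximation}\label{s2}

We first check that the hypotheses of Theorem~\ref{main} imply those of Theorem~\ref{general}. This is the only place where $D$ is required to be a K3 surface. We then set up the equations on $\Mb$ that are studied in the rest of the paper.

\subsection{Extending the K\"ahler class}

\begin{lemma}\label{semi}
In the setting of Theorem~\ref{main}, $\Mb$ is projective, $D$ is nef and big, and $\mathcal{O}_{\Mb}(D)$ has a Hermitian metric with curvature $\alpha\geq0$ and $\alpha^3\not\equiv0$.
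\end{lemma}

\begin{proof}
Since $L$ is nef and big on a K3 surface, $L^k$ is globally generated and $H^1(D,L^k)=0$ for $k\geq2$ \cite[Chapter 2, Section 3]{Huy}. So we have exact sequences
\begin{equation}
H^0(\Mb,kD)\to H^0(D,L^k)\to H^1(\Mb,(k-1)D)\to H^1(\Mb,kD)\to0.
\end{equation}
The dimension of $H^1(\Mb,kD)$ is nonincreasing, hence eventually constant. For large $k$ the first map is therefore surjective, and $|kD|$ has no base points on $D$. It has none off $D$ either. Pulling back the Fubini--Study metric and taking a $k$-th root gives $\alpha\geq0$, with $\int\alpha^3=(2\pi)^3c_1(L)^2>0$. Thus $|kD|$ defines a generically finite morphism. So $\Mb$ is Moishezon and K\"ahler, hence projective, and $D$ is nef and big.
\end{proof}

\begin{lemma}\label{lift}
The class $\mathfrak{c}$ in Theorem~\ref{main} is the restriction of a K\"ahler class on $\Mb$.
\end{lemma}

\begin{proof}
As $-K_{\Mb}$ is nef and big, Kawamata--Viehweg vanishing gives $H^2(\Mb,\mathcal{O})=0$. So $\bar{\mathfrak{c}}$ is the class of an $\mathbb{R}$-divisor. By Kodaira's lemma there is a klt pair $(\Mb,B)$ with $-(K_{\Mb}+B)$ ample. By the cone theorem, the closed cone of curves is then spanned by finitely many irreducible curves $\Gamma$; see \cite[Proposition 2.61 and Theorem 3.7]{KM}.

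Each $\Gamma$ has $D\cdot\Gamma\geq0$. If $D\cdot\Gamma=0$, then $\Gamma$ is one of the $E_i$ or is contained in $M$. In the first case $\bar{\mathfrak{c}}\cdot\Gamma=p_i(\mathfrak{c})>0$. In the second case $\bar{\mathfrak{c}}\cdot\Gamma>0$ because $\mathfrak{c}$ is K\"ahler. Hence $\bar{\mathfrak{c}}+a[D]$ is positive on all the generators when $a$ is large. It is ample by Kleiman's criterion, and it restricts to $\mathfrak{c}$.
\end{proof}

\subsection{Metrics of nonnegative Ricci curvature}

From now on we work in the setting of Theorem~\ref{general}. Scale a defining section $S$ of $D$ so that $\tau=-\log|S|^2\geq1$. Then $\tau$ is an exhaustion function on $M$ with $\ddbar\tau=\alpha$. The form $|S|^2\mu$ extends to a smooth positive volume form on $\Mb$, and $\mu(M)=\infty$.

For $\epsilon>0$, the form
\begin{equation}
\frac{\mu}{1+\epsilon e^\tau}=\frac{|S|^2\mu}{|S|^2+\epsilon}
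\end{equation}
is smooth and positive on $\Mb$. Its total mass decreases continuously from $\infty$ to $0$ as $\epsilon$ increases. For $t>1$, choose $\epsilon=\epsilon(t)$ so that this mass equals $\int(\kappa+t\alpha)^n$. The latter tends to infinity with $t$, so $\epsilon(t)\to0$. Yau's theorem \cite{Yau} gives $\psi_t\in C^\infty(\Mb)$ such that
\begin{equation}\label{MA}
\omega_t=\kappa+t\alpha+\ddbar\psi_t>0,\qquad \omega_t^n=\frac{\mu}{1+\epsilon(t)e^\tau}.
\end{equation}
In particular $\omega_t^n\leq\mu$, and $\omega_t^n\to\mu$ in $C^\infty_{\mathrm{loc}}(M)$. The function $x\mapsto\log(1+\epsilon e^x)$ is convex and increasing, so
\begin{equation}\label{ric}
\Ric(\omega_t)=\ddbar\log(1+\epsilon e^\tau)\geq0
\end{equation}
on $M$. By continuity $\Ric(\omega_t)\geq0$ on $\Mb$. On $M$ we have
\begin{equation}
\omega_t=\kappa+\ddbar\phi_t,\qquad \phi_t:=t\tau+\psi_t.
\end{equation}

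\section{Estimating the potentials}\label{s3}

This section proves \eqref{key} for all large $t$, after normalizing the additive constant in $\phi_t$. We attach a convex function $m$ to $\phi_t$, and show that $\phi_t$ rarely falls far below $m(\tau)$. We then bound $m$ from above and from below, and finally turn the lower bound into a pointwise one. We write $\phi=\phi_t$ throughout the section.

\subsection{Coordinates and two standard facts}

Fix finitely many holomorphic charts $(z,w)\in\mathbb{C}^{n-1}\times\mathbb{C}$, indexed by $j$, each defined near $\{|z|\leq2,\ |w|\leq2\}$. We require that $D=\{w=0\}$ and $\kappa=\ddbar\rho_j$ in each chart, and that the sets $V_j=\{|z|<1,\ |w|<1\}$ cover $D$. Put $y=-\log|w|^2$. Then $\tau-y$ is smooth across $D$, and $\mu$ is comparable to $|w|^{-2}$ times Lebesgue measure. In particular
\begin{equation}\label{vol}
\mu(\{\tau\leq T\})\leq CT\qquad(T\geq1).
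\end{equation}
After subtracting constants from the $\rho_j$, fix $b\geq1$ such that
\begin{equation}
|\tau-y|\leq b,\qquad -b\leq\rho_j\leq0
\end{equation}
on every $\{|z|\leq2,\ |w|\leq2\}$. Choose $T_0\geq b$ so large that $M_0=\{\tau\leq T_0\}$ contains the complement of $\bigcup_jV_j$ and $\int_{M_0}\alpha^2\wedge\kappa^{n-2}>0$. We normalize $\phi$ by
\begin{equation}\label{norm}
\max_{M_0}\phi=0,
\end{equation}
and we denote by $\Sigma_T$ the shell $\{|\tau-T|\leq1\}$.

\begin{lemma}\label{balls}
Every $x\in M$ is the center of a closed coordinate ball $B_x=\{|\xi|\leq1\}\subset\Sigma_{\tau(x)}$ on which $\mu$ is comparable to Lebesgue measure and
\begin{equation}
\kappa+\sqrt{-1}\partial\tau\wedge\bar{\partial}\tau\geq c\ddbar|\xi|^2,
\end{equation}
with constants independent of $x$.
\end{lemma}

\begin{proof}
For $x\in M_0$ this follows from compactness. Otherwise $x=(z_0,w_0)$ lies in some $V_j$, and we take $\xi=r^{-1}(z-z_0,\ w/w_0-1)$ with $r>0$ small and fixed. On this ball $\tau$ varies by $O(r)$. The lower bound holds because $dz$ and $dw/w+\partial\tau$ are bounded with respect to $\kappa$.
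\end{proof}

The first standard fact is H\"ormander's exponential integrability estimate.

\begin{lemma}\label{hor}
Let $U$ be a connected complex manifold with a smooth volume form $dV$ and a smooth closed real $(1,1)$-form $\theta$. Let $F\subset U$ be compact and $a>0$. There are $\gamma,C>0$ such that $\int_Fe^{-\gamma u}dV\leq C$ for every $\theta$-psh function $u$ with $\sup_Uu\leq a$ and $\sup_Fu\geq-a$.
\end{lemma}

For concentric balls this is in \cite[Section 4.4]{Hor}. The general case follows along a finite chain of coordinate balls, since the integral bound on one ball bounds from below the supremum on an overlapping one; compare \cite[Proposition 2.1]{Tian87}.

The second is the comparison principle of Bedford and Taylor \cite{BT}, which we need only for smooth functions.

\begin{lemma}\label{comp}
Let $u,v$ be smooth $\kappa$-psh functions on an open set $G\subset M$, and suppose that $W=\{u<v\}$ is relatively compact in $G$. Then
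\begin{equation}
\int_W(\kappa+\ddbar v)^n\leq\int_W(\kappa+\ddbar u)^n.
\end{equation}
\end{lemma}

\begin{proof}
Put $f=v-u$. The difference of the two integrands is $\ddbar f\wedge\Theta$, where $\Theta=\sum_{k=0}^{n-1}(\kappa+\ddbar u)^k\wedge(\kappa+\ddbar v)^{n-1-k}$ is closed and nonnegative. If $\chi$ is smooth, nondecreasing and zero on $(-\infty,0]$, then
\begin{equation}
\int_G\chi(f)\ddbar f\wedge\Theta=-\int_G\chi'(f)\sqrt{-1}\partial f\wedge\bar{\partial}f\wedge\Theta\leq0.
\end{equation}
Let $\chi$ increase to the indicator function of $(0,\infty)$.
\end{proof}

\subsection{Convexity and integrability on shells}

For $T\geq0$ define
\begin{equation}
m(T)=\max_j\ \max\{(\phi+\rho_j)(z,w):\ |z|\leq1,\ y=T\}.
\end{equation}
For fixed $j$ and $z$, the function $\phi+\rho_j$ is subharmonic in $w\neq0$. By the three circles theorem, its maximum on the circle $\{y=T\}$ is convex in $T$. Hence $m$ is convex. Since $\{y=0\}\subset M_0$, we have $m(0)\leq0$. It follows that $m(T)/T$ is nondecreasing, and so is $m^+=\max(m,0)$. Every point of $M\setminus M_0$ lies in some $V_j$ and has $0<y\leq\tau+b$ there. Thus
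\begin{equation}\label{below}
\phi\leq m^+(\tau+b)+b\qquad\text{on }M.
\end{equation}

Since $\phi-t\tau$ is bounded for each $t$, we have $m(T)/T\to t$ as $T\to\infty$. So the number
\begin{equation}
A=\max\Bigl\{1,\ \sup_{T\geq1}T^{-3/2}m(T)\Bigr\}
\end{equation}
is finite. It may depend on $t$, and we keep track of it until Proposition~\ref{upper}.

\begin{lemma}\label{shell}
There is a constant $T_1$ such that, whenever $T\geq T_1$ and $m(T)\geq0$,
\begin{equation}
\int_{\Sigma_T}\exp\Bigl(\gamma\,\frac{m(T)-\phi}{A\sqrt{T}}\Bigr)\mu\leq C.
\end{equation}
The constants $T_1,\gamma,C$ do not depend on $A$.
\end{lemma}

\begin{proof}
Take $T_1\geq\max(5b,T_0+2)$. In the $j$-th chart consider
\begin{equation}
Q_j=\{|z|\leq1,\ |y-T|\leq2b\}\subset U_j=\{|z|<2,\ |y-T|<3b\}.
\end{equation}
We have $\Sigma_T\cap V_j\subset Q_j$, so the $Q_j$ cover $\Sigma_T$. In the coordinates $(z,e^{T/2}w)$ the sets $Q_j$ and $U_j$ are independent of $T$, and $\mu$ is uniformly comparable to Lebesgue measure. Hence Lemma~\ref{hor} applies to them with constants independent of $T$.

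By convexity and $m(T)\geq0$,
\begin{equation}
m(T+5b)-m(T)\leq\frac{5b}{T}\bigl(m(2T)-m(T)\bigr)\leq15bA\sqrt{T}.
\end{equation}
On $U_j$ we have $\tau<T+4b$. So by \eqref{below} the plurisubharmonic functions
\begin{equation}
u_j=\frac{\phi+\rho_j-m(T)}{A\sqrt{T}}
\end{equation}
satisfy $u_j\leq16b$ on $U_j$. For an index $j$ realizing $m(T)$ we also have $\sup_{Q_j}u_j\geq0$, and Lemma~\ref{hor} gives
\begin{equation}\label{chart}
\int_{Q_j}e^{-\gamma u_j}\mu\leq C.
\end{equation}

Suppose that \eqref{chart} holds for $j$ and that $V_j\cap V_k$ meets $D$. Then $V_j\cap V_k$ contains a fixed polydisc centered on $D$. After enlarging $T_1$, this gives $\mu(V_j\cap V_k\cap\Sigma_T)\geq c$. So \eqref{chart} forces $u_j\geq-C$ at some point of $Q_j\cap Q_k$. Since $|u_j-u_k|\leq b$ there, Lemma~\ref{hor} gives \eqref{chart} for $k$, with new constants. As $D$ is connected, finitely many steps reach every chart. The lemma follows because $\rho_j\leq0$.
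\end{proof}

\subsection{Growth of the convex function}

For the upper bound, the comparison principle shows that the set $\{\phi<s\tau\}$ has measure at least $cs^2$. If $m$ has slope at least $2s$ beyond a level $R$, then Lemma~\ref{shell} confines almost all of this set to $\{\tau\leq R\}$. These two facts force $s^2\leq CR$.

\begin{proposition}\label{upper}
We have $A\leq C$. Consequently $\phi\leq C\tau^{3/2}$ on $M$.
\end{proposition}

\begin{proof}
We may assume $A>1$. Since $m$ grows linearly, there is $R\geq1$ with $m(R)=AR^{3/2}$. Put $s=\frac12A\sqrt{R}$. The monotonicity of $m(T)/T$ gives
\begin{equation}
m(T)\geq2sT\quad\text{for }T\geq R,\qquad t\geq2s.
\end{equation}
Hence $\phi-s\tau\to+\infty$ at $D$, and $W=\{\phi<s\tau\}$ is relatively compact in $M$. By \eqref{norm} it contains $M_0$. Lemma~\ref{comp} and the choice of $M_0$ give
\begin{equation}\label{mass}
cs^2\leq\int_{M_0}(\kappa+s\alpha)^n\leq\int_W(\kappa+s\alpha)^n\leq\int_W\omega_t^n\leq\mu(W).
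\end{equation}

Let $T\geq\max(R,T_1)$. On $W\cap\Sigma_T$ we have
\begin{equation}
m(T)-\phi\geq2sT-s(T+1)\geq\frac{sT}{2}\geq\frac{AT}{4}.
\end{equation}
So Lemma~\ref{shell} gives $\mu(W\cap\Sigma_T)\leq Ce^{-\gamma\sqrt{T}/4}$. Summing over integers $T$, and using \eqref{vol} for the rest of $W$, we obtain $\mu(W)\leq CR$. By \eqref{mass}, $A^2R=4s^2\leq CR$, so $A\leq C$. The bound on $\phi$ follows from \eqref{below}.
\end{proof}

Now $\phi$ is uniformly bounded above on compact sets, and $\max_{M_0}\phi=0$. Let $F\subset M$ be compact. Applying Lemma~\ref{hor} on a connected, relatively compact neighborhood of $F\cup M_0$, we get constants independent of $t$ such that
\begin{equation}\label{local}
\int_Fe^{-\gamma_F\phi}\mu\leq C_F.
\end{equation}
The lower bound for $m$ uses the comparison principle in the opposite direction, together with $\mu(M)=\infty$.

\begin{proposition}\label{growth}
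There is a constant $T_2$ such that $m(T)\geq2T$ for all $T\geq T_2$ and all large $t$.
\end{proposition}

\begin{proof}
Put $I=\int_{\Mb}(\kappa+3\alpha)^n$ and fix a compact set $F\subset M$ with $\mu(F)\geq4I$. Let $t$ be so large that $\omega_t^n\geq\mu/2$ on $F$. Suppose that $T>\max_F\tau$ and $m(T+b)<2(T+b)$. It suffices to bound $T$ from above.

Let $v=3\tau-T+3b$. By \eqref{below}, $\phi<2T+3b=v$ on $\{\tau=T\}$. So $W=\{\tau<T,\ v<\phi\}$ is relatively compact in $\{\tau<T\}$, and Lemma~\ref{comp} gives
\begin{equation}
\frac12\mu(W\cap F)\leq\int_W\omega_t^n\leq\int_W(\kappa+3\alpha)^n\leq I.
\end{equation}
Thus $\mu(F\setminus W)\geq2I$. On $F\setminus W$ we have $\phi\leq v\leq C-T$. Then \eqref{local} gives $2Ie^{\gamma_F(T-C)}\leq C_F$, which bounds $T$.
\end{proof}

\subsection{The pointwise lower bound}

So far $\phi$ is bounded below only outside a set of small measure. We now show, as in \cite{Blocki}, that $\phi$ stays close to a low value at a minimum point on a set whose measure is only polynomially small. The exponential bound of Lemma~\ref{shell} then limits how low that value can be.

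\begin{proposition}\label{lower}
For all large $t$ we have $\phi\geq\tau-C$ on $M$.
\end{proposition}

\begin{proof}
Let $v=\tau+\tau^{-1}$. Since $\tau\geq1$ and $\alpha\geq0$,
\begin{equation}\label{v}
\kappa+\ddbar v\geq\tau^{-3}\bigl(\kappa+\sqrt{-1}\partial\tau\wedge\bar{\partial}\tau\bigr).
\end{equation}
As $t>1$, the function $\phi-v$ tends to $+\infty$ at $D$. Let $-H$ be its minimum, attained at $x$, and put $T=\tau(x)$. We must bound $H$ from above.

By \eqref{v} and Lemma~\ref{balls}, we can take $\lambda=cT^{-3}\leq1$ such that $\lambda\ddbar|\xi|^2\leq\kappa+\ddbar v$ on $B_x$. The function
\begin{equation}
f=\phi-v+H+\lambda|\xi|^2
\end{equation}
vanishes at the center of $B_x$, is at least $\lambda$ on the boundary, and satisfies $\ddbar f\leq\omega_t$. Let $\nabla f$ and $\nabla^2f$ be its Euclidean gradient and real Hessian, and put
\begin{equation}
P=\{\xi\in B_x:\ \nabla^2f\geq0,\ f\leq1\}.
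\end{equation}
If $p\in\mathbb{R}^{2n}$ and $|p|<\lambda/2$, then $f-p\cdot\xi$ has a nonpositive interior minimum. The minimum point belongs to $P$, and $\nabla f=p$ there. So $\nabla f(P)$ contains a ball of radius $\lambda/2$. On $P$ we have
\begin{equation}
\det\nabla^2f\leq4^n\bigl(\det f_{k\bar{l}}\bigr)^2\leq C.
\end{equation}
The first inequality is Minkowski's determinant inequality, applied to $\nabla^2f$ and its conjugate by the complex structure. The second follows from $0\leq\ddbar f\leq\omega_t$ and $\omega_t^n\leq\mu$. The area formula now gives $\mu(P)\geq c\lambda^{2n}$. Since $P\subset\Sigma_T$, we have shown
\begin{equation}\label{P}
\mu(P)\geq cT^{-6n},\qquad \phi\leq v-H+1\leq T+3-H\quad\text{on }P.
\end{equation}

If $T\leq\max(T_1,T_2)$, then $P$ lies in a fixed compact set, and \eqref{local} and \eqref{P} give $H\leq C$. Otherwise $m(T)\geq2T$ by Proposition~\ref{growth}, and Lemma~\ref{shell} gives
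\begin{equation}
cT^{-6n}\exp\Bigl(\gamma\,\frac{T+H-3}{A\sqrt{T}}\Bigr)\leq C.
\end{equation}
Since $A\leq C$, this implies $H\leq3+C\sqrt{T}(1+\log T)-T$. The right side is bounded above for $T\geq1$.
\end{proof}

Propositions~\ref{upper} and~\ref{lower} together prove \eqref{key}.

\section{Existence and completeness of the limit}\label{s4}

It remains to let $t\to\infty$. Both steps below combine the estimate \eqref{key} with the Ricci bound \eqref{ric}. We write $\Delta_t=\Delta_{\omega_t}$, so that on $M$
\begin{equation}\label{lap}
\Delta_t\phi_t=n-\tr_{\omega_t}\kappa\leq n.
\end{equation}

\subsection{Passing to the limit}

\begin{proposition}\label{limit}
Along a sequence $t\to\infty$, the functions $\phi_t$ converge in $C^\infty_{\mathrm{loc}}(M)$ to a function $\phi$. The form $\omega=\kappa+\ddbar\phi$ is K\"ahler, and $\omega^n=\mu$.
\end{proposition}

\begin{proof}
Since $\Ric(\omega_t)\geq0$, the Chern--Lu inequality \cite{Lu} gives
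\begin{equation}
\Delta_t\log\tr_{\omega_t}\kappa\geq-\Lambda\tr_{\omega_t}\kappa,
\end{equation}
where $\Lambda\geq0$ depends only on an upper bound for the bisectional curvature of $\kappa$. By \eqref{lap},
\begin{equation}
\Delta_t\bigl(\log\tr_{\omega_t}\kappa-(\Lambda+1)\phi_t\bigr)\geq\tr_{\omega_t}\kappa-n(\Lambda+1).
\end{equation}
The function in parentheses tends to $-\infty$ at $D$, so it has a maximum in $M$. At that point $\tr_{\omega_t}\kappa\leq n(\Lambda+1)$. As $\phi_t\geq-C$, we conclude that
\begin{equation}
\tr_{\omega_t}\kappa\leq Ce^{(\Lambda+1)\phi_t}\qquad\text{on }M.
\end{equation}
By \eqref{key}, this bounds $\omega_t$ from below on each compact subset of $M$. The inequality $\omega_t^n\leq\mu$ then bounds it from above.

So $\phi_t$ and $\ddbar\phi_t$ are locally uniformly bounded, and the right side of \eqref{MA} converges smoothly on $M$ to a positive volume form. The interior $C^{2,\beta}$ estimate for the complex Monge--Amp\`ere equation (see \cite{Wang}) and the Schauder estimates give local bounds on all derivatives of $\phi_t$. A diagonal subsequence converges as claimed.
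\end{proof}

\subsection{Completeness}

We use the Harnack inequality of Li and Yau \cite[Section 2]{LY} in the following form. Let $h(x,\sigma)$ be a positive solution of the heat equation, for times $\sigma>0$, on a compact $n$-dimensional K\"ahler manifold of nonnegative Ricci curvature. Then
\begin{equation}\label{harnack}
h(x,\sigma)\leq C_n\,h(x_0,2\sigma)\qquad\text{whenever }\dist(x_0,x)^2\leq\sigma,
\end{equation}
where $C_n$ depends only on $n$.

\begin{proposition}\label{complete}
Fix $x_0\in M$. The metric $\omega$ of Proposition~\ref{limit} satisfies
\begin{equation}\label{dist}
\tau(x)\leq C\bigl(1+\dist_\omega(x_0,x)\bigr)^2\qquad\text{for all }x\in M.
\end{equation}
In particular it is complete.
\end{proposition}

\begin{proof}
By \eqref{key}, there is a constant $C_0$ with $u_t:=\phi_t+C_0\geq\tau\geq1$. Put
\begin{equation}
v_t=\tau-\frac{u_t}{t}=-\frac{\psi_t+C_0}{t}.
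\end{equation}
The function $v_t$ is smooth on all of $\Mb$, and $v_t\to\tau$ pointwise on $M$ by \eqref{key}. From \eqref{lap} and $\alpha\geq0$ we get
\begin{equation}
\Delta_tu_t\leq n,\qquad \Delta_tv_t\geq-n,\qquad \max(v_t,1)\leq u_t
\end{equation}
on $M$. The second inequality extends to $\Mb$ by continuity.

Let $h_t$ solve $\partial_\sigma h_t=\Delta_th_t$ on $\Mb$ with initial value $\max(v_t,1)$. It is positive, and
\begin{equation}\label{sandwich}
v_t-n\sigma\leq h_t(\cdot,\sigma)\leq u_t+n\sigma.
\end{equation}
The left inequality is the maximum principle on $\Mb$. The right one is the maximum principle on $M$, which applies because $h_t$ is bounded and $u_t\to+\infty$ at $D$.

Take a path in $M$ from $x_0$ to $x$, of $\omega$-length $\ell$, and put $\sigma=(1+\ell)^2$. For large $t$ in our sequence its $\omega_t$-length is at most $1+\ell$. Then \eqref{harnack} and \eqref{sandwich} give
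\begin{equation}
v_t(x)\leq n\sigma+C_n\bigl(u_t(x_0)+2n\sigma\bigr)\leq C(1+\ell)^2.
\end{equation}
Letting $t\to\infty$ and taking the infimum over paths proves \eqref{dist}. Since $\tau$ is an exhaustion function, closed $\omega$-balls are compact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Propositions~\ref{limit} and~\ref{complete} give a complete K\"ahler metric $\omega=\kappa+\ddbar\phi$ satisfying \eqref{mu}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The K3 surface $D$ is connected, and Lemma~\ref{semi} supplies $\alpha\geq0$ with $\alpha^2\not\equiv0$. By Lemma~\ref{lift} there is a K\"ahler form $\kappa$ on $\Mb$ with $[\kappa|_M]=\mathfrak{c}$. Theorem~\ref{general} with $n=3$ gives a complete K\"ahler metric $\omega_{\mathrm{CY}}=\kappa+\ddbar\phi$ on $M$ with
\begin{equation}
[\omega_{\mathrm{CY}}]=\mathfrak{c},\qquad \omega_{\mathrm{CY}}^3=6\sqrt{-1}\,\Omega_M\wedge\overline{\Omega}_M.
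\end{equation}
It is Ricci-flat because $\Omega_M$ is holomorphic and nowhere zero on $M$.
\end{proof}

\begin{thebibliography}{CDS15}

\bibitem[BT82]{BT} E.~Bedford and B.~A.~Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

\bibitem[BG22]{BG} O.~Biquard and H.~Guenancia, \emph{Degenerating K\"ahler--Einstein cones, locally symmetric cusps, and the Tian--Yau metric}, Invent. Math. \textbf{230} (2022), 1101--1163.

\bibitem[Blo11]{Blocki} Z.~B\l ocki, \emph{On the uniform estimate in the Calabi--Yau theorem, II}, Sci. China Math. \textbf{54} (2011), 1375--1377.

\bibitem[CDS15]{CDS} X.~Chen, S.~Donaldson and S.~Sun, \emph{K\"ahler--Einstein metrics on Fano manifolds. I: Approximation of metrics with cone singularities}, J. Amer. Math. Soc. \textbf{28} (2015), 183--197.

\bibitem[Che24]{Chen} Y.~Chen, \emph{Calabi--Yau metrics of Calabi type with polynomial rate of convergence}, arXiv:2404.18070.

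\bibitem[CL22]{CL} T.~C.~Collins and Y.~Li, \emph{Complete Calabi--Yau metrics in the complement of two divisors}, arXiv:2203.10656.

\bibitem[Hei10]{Hein} H.-J.~Hein, \emph{On gravitational instantons}, Ph.D. thesis, Princeton University, 2010.

\bibitem[Hor90]{Hor} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem[Huy16]{Huy} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[LL26]{LL} J.~Li and Y.~Liu, \emph{Complete Calabi--Yau metrics on complements of anticanonical divisors with ample components}, arXiv:2612.20812.

\bibitem[LY86]{LY} P.~Li and S.-T.~Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.

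\bibitem[Li19]{Li} Y.~Li, \emph{SYZ conjecture for Calabi--Yau hypersurfaces in the Fermat family}, arXiv:1912.02360.

\bibitem[Liu26]{Liu} J.~Liu, \emph{Complete Ricci-flat K\"ahler metrics with prescribed asymptotic cones}, arXiv:2612.13279.

\bibitem[Lu68]{Lu} Y.-C.~Lu, \emph{Holomorphic mappings of complex manifolds}, J. Differential Geom. \textbf{2} (1968), 299--312.

\bibitem[Son26]{Song} Y.~Song, \emph{Tian--Yau-type metrics from K3 divisors with ADE contractions}, arXiv:2611.34583.

\bibitem[Tia87]{Tian87} G.~Tian, \emph{On K\"ahler--Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$}, Invent. Math. \textbf{89} (1987), 225--246.

\bibitem[Tia15]{Tian15} G.~Tian, \emph{K-stability and K\"ahler--Einstein metrics}, Comm. Pure Appl. Math. \textbf{68} (2015), 1085--1156.

\bibitem[TY90]{TY} G.~Tian and S.-T.~Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. \textbf{3} (1990), 579--609.

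\bibitem[Wan12]{Wang} Y.~Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge--Amp\`ere equations}, Math. Res. Lett. \textbf{19} (2012), 939--946.

\bibitem[Yau78]{Yau} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation. I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
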